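\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{hypH}{Hypothesis (H)}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cX}{\mathcal X}
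\newcommand{\cY}{\mathcal Y}\newcommand{\LL}{\mathbb L}\newcommand{\VV}{\mathbb V}
\newcommand{\pp}{\mathfrak p}\newcommand{\mm}{\mathfrak m}\newcommand{\jj}{\mathbf j}
\newcommand{\ff}{\mathbf f}\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}\newcommand{\x}{\times}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\lead}{lt}
\DeclareMathOperator{\Sha}{Sha}

\title{Heegner classes and Hilbert modular forms of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the rank zero case of the Birch--Swinnerton-Dyer conjecture for conjugate self-dual modular abelian varieties of $\mathrm{GL}_2$-type over a CM field, in all the signatures for which the associated Hilbert modular form has weight one at some place. Nonvanishing of the central $L$-value implies that the Mordell--Weil group is finite, and that the Tate--Shafarevich group has no $p$-torsion for a set of primes $p$ of positive density. Such forms do not occur in the Betti cohomology of Shimura varieties. The proof reduces Waldspurger's period modulo an inert prime $p$, and uses Heegner points on Shimura curves ramified above $p$, together with a ramification bound on Drinfeld's upper half plane.
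\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field and let $K/F$ be a totally imaginary quadratic extension. Let $A$ be an abelian variety over $K$, and let $E\subset\End_K(A)\otimes\Q$ be a number field of degree $\dim A$. Fix an embedding $E\subset\ol\Q\subset\C$. The first \'etale cohomology groups of $A$ form an $E$-rational compatible system of rank two, whose $L$-function we denote by $L(A,s)$. The conjecture of Birch and Swinnerton-Dyer, in the form with coefficients due to Deligne and Gross, asserts that
\begin{equation}\label{BSD}\tag{BSD}
\ord_{s=1}L(A,s)\overset{?}{=}\dim_E\bigl(A(K)\otimes\Q\bigr).
\end{equation}
We are concerned with the case where $L(A,s)$ is the self-dual Rankin--Selberg convolution of a Hilbert modular form with a theta series.

\begin{hypH}
There are a unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2(\A_F)$ with central character $\omega_\pi$, a Hecke character $\chi$ of $K$ with $\omega_\pi\cdot\chi|_{\A_F^\x}=1$, and a nonempty set $\Sigma$ of real places of $F$, such that:
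\begin{itemize}
\item[(a)] $L(A,s)$ and $L(s-\frac12,\pi_K\otimes\chi)$ have the same Euler factors at almost all primes of $K$;
\item[(b)] for $\sigma\in\Sigma$, $\pi_\sigma$ is the limit of discrete series of weight one and $\chi_\sigma(z)=(z/|z|)^{\pm1}$;
\item[(c)] for real $\sigma\notin\Sigma$, $\pi_\sigma$ is the discrete series of weight two and $\chi_\sigma=1$;
\item[(d)] $E$ is its own commutant in $\End_K(A)\otimes\Q$.
\end{itemize}
\end{hypH}

Here $\pi_K$ is the base change of $\pi$, and (d) says that $A$ has no complex multiplication over $K$ commuting with $E$. Nothing is assumed about the ramification of $\pi$, $\chi$ or $K/F$.

Let $\cP$ be the set of rational primes $p$ that split completely in $F$ and whose prime divisors in $F$ are all inert in $K$. It has positive density, since complex conjugation is central in the Galois closure of $K$. Our main result is the following.

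\begin{thma}
Assume Hypothesis {\rm(H)}. If $L(A,1)\neq0$, then $A(K)$ is finite, and
\[
\Sha(A/K)[p^\infty]=0\quad\text{for all but finitely many }p\in\cP.
\]
\end{thma}

\begin{rem}
The set $\Sigma$ records the signature of $A$. The two embeddings of $K$ above a real place $\sigma$ occur in $\Lie(A)\otimes_E\C$ with multiplicities $(1,1)$ if $\sigma\notin\Sigma$, and $(2,0)$ or $(0,2)$ if $\sigma\in\Sigma$. The excluded case $\Sigma=\emptyset$ is that of a form of parallel weight two twisted by a finite order character. There the finiteness of $A(K)$ is the subject of the work of Kolyvagin--Logach\"ev \cite{KL}, Zhang \cite{Zha}, Bertolini--Darmon \cite{BD97,BD05}, Longo \cite{Lon} and Nekov\'a\v r \cite{Nek}. Theorem~A treats all the other signatures.
\end{rem}

Hypothesis (H) is stable under anticyclotomic twists of finite order, so the theorem extends to ring class fields.

\begin{thmb}
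Assume Hypothesis {\rm(H)}. Let $\varphi$ be a finite order character of $\A_K^\x/K^\x\A_F^\x$, and let $H/K$ be the extension it cuts out. If $L(A,\varphi,1)\ne0$, then $(A(H)\otimes_{\Z}\Q\otimes_E\C)^\varphi=0$.
\end{thmb}

Abelian varieties of mixed signature occur in classical families. Let $n$ be an odd prime, suppose that $F\supset\Q(\mu_n)^+$, and put $K=F(\mu_n)$. The Jacobian $J$ of the hypergeometric curve
\[
y^n=x^{a_1}(x-1)^{a_2}(x-t)^{a_3}\qquad\bigl(t\in F\smallsetminus\{0,1\},\quad n\nmid a_1a_2a_3(a_1+a_2+a_3)\bigr)
\]
has dimension $n-1$, and $E=\Q(\mu_n)$ acts on $J_K$. When $J_K$ has no complex multiplication and its signature is not everywhere $(1,1)$, the Langlands conjectures predict that it satisfies (H). For the genus four curves $y^5=x(x-1)(x-t)$, for instance, $\Sigma$ consists of half of the real places.

\begin{corc}
Suppose that $J_K$ satisfies {\rm(H)} for every complex embedding of $E$. If the Hasse--Weil $L$-function of $J/F$ does not vanish at $s=1$, then $J(F)$ is finite.
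\end{corc}

The places of $\Sigma$ are those at which the theta series of $\chi$ has larger weight than $\pi$. Our starting point is the work of Castella and Hsieh \cite{CH}. They treated this range for $F=\Q$ and even weight, by interpolating generalized Heegner cycles at a split prime $p$ and proving an explicit reciprocity law; see also the recent work \cite{BSV}. For $F=\Q$ and weight one, $A$ is an Artin twist of a CM abelian variety, and such twists are accessible through Beilinson--Flach elements \cite{BDR,KLZ}. These methods cross the boundary between two ranges of weights at a single archimedean place. Here it has to be crossed at $\#\Sigma$ places at once. In addition $\pi$ is not cohomological, and when both weights occur it has no associated $\mathrm{GL}_2$-valued Galois representation over $F$ (see \cite{DLP}). We know of no published result towards \eqref{BSD} for non-CM varieties of mixed signature.

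The proof works modulo a large \emph{inert} prime $p$ and uses no $p$-adic $L$-function. By Waldspurger's theorem, a certain sum of values of a holomorphic modular form at CM points is nonzero. These points are supersingular modulo $p$. Following an idea of Serre \cite{Ser}, extended to higher dimension by Ghitza \cite{Ghi} and Reduzzi \cite{Red}, we view the reduction of the sum as the toric period of a function $\phi$ on a totally definite quaternion algebra. This algebra is ramified at the set $\Sigma_p$ of $p$-adic places corresponding to $\Sigma$. After a twist that exists only in characteristic $p$, the function $\phi$ has parallel weight two (Proposition~\ref{P:transfer}). The level raising method of \cite{BD05,Lon,Nek}, applied at Kolyvagin's primes \cite{Kol}, then gives Heegner classes whose ramification is measured by the period (Theorem~\ref{T:ERL}).

The new difficulty is at $\Sigma_p$. There the Heegner points lie on Drinfeld's first covering, whereas $A$ has good reduction, so there is no formal reason for the classes to satisfy the Selmer condition of $A$. We show that the obstruction is a section of a line bundle of negative degree on a component of the special fibre, and therefore vanishes (Proposition~\ref{P:key}).

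\begin{rem}
As in the original theorems of Kolyvagin, modularity is a hypothesis, and we do not prove it for the curves above. By \cite{PS}, it holds with $\Sigma$ the set of all real places for the twist of a CM elliptic curve over $F$ by a two-dimensional Artin representation of $G_F$ that is irreducible over $K$ and has determinant the character of $K/F$. Here $K$ is the field of definition of the endomorphisms. We prove nothing about the $p$-part of $\Sha$ for $p\notin\cP$, or about analytic rank one; in particular, the rank one problem raised in \cite{CH} is not settled here.
\end{rem}

\subsection*{Notation and definitions}
For a $\Q$-algebra $R$ we write $\wh R$ for its finite adeles and $\wh R^{p}$ for those away from $p$. Reciprocity maps send uniformizers $\varpi_w$ to geometric Frobenius elements $\Fr_w$. The letter $c$ denotes a complex conjugation. On functions on the adelic points of a quaternion algebra, $T_w$ is the sum of the right translates by the cosets in the double coset of $\mathrm{diag}(\varpi_w,1)$, and $S_w$ is translation by $\varpi_w$.

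Ramification groups $G^t$ are in Serre's upper numbering. Put $e=p^2-1$. The \emph{fundamental characters} of the inertia group of $\Q_p$ are $\theta:g\mapsto g(p^{1/e})/p^{1/e}\in\F_{p^2}^\x$ and $\theta^p$. Under local class field theory for $\Q_{p^2}$ they correspond to the two ring homomorphisms $\Z_{p^2}\to\F_{p^2}$.

We use Chevalley's theorem \cite{Che}: every subgroup of finite index of $\cO_F^\x$ contains a congruence subgroup of level prime to any given finite set of primes. Replacing $A$ by an isogenous variety, we assume that $\cO_E$ acts on $A$. Up to \S\ref{SS:descent} inclusive, we assume (H) and $L(A,1)\neq0$. We fix embeddings $\tau_\sigma:K\to\C$ above the real places such that $\chi_\sigma(z)=|\tau_\sigma z|/\tau_\sigma z$ for $\sigma\in\Sigma$.

\section{Unitary Shimura varieties and CM points}

\subsection{Waldspurger's theorem}
The local factors of both $L$-functions in (H)(a) are finite and nonzero at $s=1$, so $L(\frac12,\pi_K\otimes\chi)\neq0$. By \cite{Wal} there are a quaternion algebra $B\supset K$ over $F$ and a form $f_0$ in the transfer $\pi^B$ of $\pi$ with
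\[
\int_{K^\x\A_F^\x\bs\A_K^\x}f_0(t)\chi(t)\,dt\neq0.
\]
Among the real places, $B$ is split exactly at $\Sigma$. Indeed, the weight one representation is not square integrable, and the weight two representation has no vector of weight zero. We may assume that $K_\infty^\x$ acts on $f_0$ by $\chi_\infty^{-1}$. Then $f_0$ is a lowest weight vector at $\sigma\in\Sigma$, and is $B_\sigma^\x$-invariant at the other real places.

Write $B=K\oplus\jj K$ with $\jj x=\bar x\jj$ and $\jj^2\in\cO_F$, and put $\Lambda=\cO_K\oplus\jj\cO_K$. We regard $B$ as a right $K$-vector space, with the hermitian form $(x,y)$ given by the $K$-component of $\bar xy$. Its similitude group is $G=(K^\x\x B^\x)/F^\x$. Here $(a,b)$ acts by $x\mapsto bxa$, with multiplier $\nu=a\bar a\nrd(b)$. Let $G^1=\ker\nu$. The function
\[
\tilde f_0(a,b)=\chi(a)^{-1}f_0(b)
\]
is an automorphic form on $G$.

Fix $\delta\in\cO_K$ with $i\tau_\sigma(\delta)>0$ for all $\sigma$. Let $N\geq3$ be divisible by $\delta$, by $\jj^2$, by the discriminant of $K$ and by the primes of bad reduction of $A$. Let $U_G\subset G(\wh F)$ be the group of automorphisms of $\Lambda\otimes\wh\Z$ that are trivial modulo $N$, and put $U_B=U_G\cap\wh B^\x$ and $U_K=U_B\cap\wh K^\x$. We take $N$ so divisible that $U_G$ fixes $\tilde f_0$ and $\chi(U_K)=1$. With $\cC=K^\x\bs\wh K^\x/U_K$, we then have
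\begin{equation}\label{E:wald}
\sum_{t\in\cC}\chi(t)f_0(t)\neq0.
\end{equation}

\subsection{The moduli space}
Let $i_\sigma=\tau_\sigma^{-1}(i)\in K_\sigma$. Define a complex structure $J_0$ on $B\otimes\R$ as left multiplication by $i_\sigma$ for $\sigma\in\Sigma$, and right multiplication by $i_\sigma$ for $\sigma\notin\Sigma$. Its orbit $\mathfrak H$ under $G(F_\infty)^+$ is a product of $\#\Sigma$ upper half planes. Each $J\in\mathfrak H$ defines an abelian variety $\cA_J=(B\otimes\R)/\Lambda$ with an action of $\cO_K$ and a polarization $\lambda_J$ given by $\mathrm{Tr}_{K/\Q}(\delta(x,y))$.

Consider triples $(\cA,\lambda,\eta)$, where:
\begin{itemize}
\item $\cA$ is an abelian variety up to isogeny, with a $K$-action of the same signature as $\cA_{J_0}$;
\item $\lambda$ is a polarization inducing complex conjugation on $K$;
\item $\eta$ is a $U_G$-orbit of $K$-linear similitudes from $\wh B$ to the adelic Tate module of $\cA$, with multiplier in $\wh F^\x$.
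\end{itemize}
We do not identify $\lambda$ with its multiples. The triples $(\cA_J,\lambda_J,g)$ fill out a union $\cM$ of connected components of the moduli space over $\ol\Q$, with
\[
\cM(\C)=G^1(F)\bs\mathfrak H\x G(\wh F)/U_G.
\]
Each component is smooth and quasi-projective. The group $F_+^\x$ of totally positive elements acts on $\cM$ by scaling $\lambda$. Its orbits on the components form the finite set $G(F)^+\bs G(\wh F)/U_G$.

For $p\nmid N$, fix $\imath_p:\ol\Q\to\ol\Q_p$. The components with $g\in G(\wh F^p)$ have a smooth model $\cM_p$ over $\ol\Z_p$. It is a union of components of the scheme classifying triples up to prime-to-$p$ isogeny, with $\lambda$ of degree prime to $p$ and $\eta$ defined away from $p$ (see \cite[\S5]{Kot}).

The variety $\cA_0=\cA_{J_0}$, with polarization $\lambda_0$, is the product $\cA_1\x\cA_2$ corresponding to $K\oplus\jj K$. Both factors have complex multiplication by $\cO_K$. The CM type of $\cA_1$ is $\{\tau_\sigma\}$, and that of $\cA_2$ differs from it exactly at $\Sigma$.

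\subsection{Modular forms}
For $\sigma\in\Sigma$ let $\omega_\sigma$ be the line bundle of invariant differentials on which $K$ acts by $\tau_\sigma$. Put $\omega=\bigotimes_{\sigma\in\Sigma}\omega_\sigma$, and fix a $\ol\Q$-basis $\omega_0$ of its fibre at $\cA_0$. For totally positive $u$ put
\[
m(u)=\prod_{\sigma\in\Sigma}\sigma(u)^{1/2}.
\]
By a \emph{modular form} we mean an algebraic section $\ff$ of $\omega$ on $\cM$ such that
\begin{equation}\label{E:scale}
\ff(\cA,u\lambda,\eta)=m(u)\,\ff(\cA,\lambda,\eta)\qquad(u\in F_+^\x).
\end{equation}
We attach to it the function $f$ on $\wh B^\x/U_B$ defined by $\ff(\cA_0,\lambda_0,g)=f(g)\omega_0$.

\begin{prop}\label{P:alg}
There is a modular form $\ff$ over $\ol\Q$ such that $f$ has the same eigenvalues as $\pi$ under $T_w$ and $S_w$ for $w\nmid N$, and
\[
P(f):=\sum_{t\in\cC}\chi(t)f(t)\in\ol\Q^\x.
\]
There is a multiple $N'$ of $N$ such that, for all $p\nmid N'$ and all $\imath_p$, the form $\ff$ extends to $\cM_p$ and $\omega_0$ is a $\ol\Z_p$-basis of $\omega$ at $\cA_0$.
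\end{prop}

\begin{proof}
For $h\in G(F_\infty)^+$ and $g\in G(\wh F)$ put
\[
\ff_0(hJ_0,g)=m(\nu(h))\,\tilde f_0(h,g)\cdot(h^{-1})^*\omega_0.
\]
At $\sigma\in\Sigma$, an element $(a,t)$ of the stabilizer of $J_0$ multiplies the three factors by $|at|$, $at/|at|$ and $(at)^{-1}$. At the other real places it fixes all three. So $\ff_0$ is well defined, and it is holomorphic because $f_0$ is killed by the lowering operators. An element $\gamma\in G(F)^+$ is an isomorphism from $(\cA_J,\nu(\gamma)\lambda_J,g)$ to $(\cA_{\gamma J},\lambda_{\gamma J},\gamma g)$. Hence $\ff_0$ descends to $\cM(\C)$ and satisfies \eqref{E:scale}. Being a holomorphic cusp form on each component, it is algebraic.

The space of modular forms, the Hecke operators and the functional $P$ are defined over $\ol\Q$. Note here that the values of $\chi$ on $\wh K^\x$ are algebraic, since they are so on the subgroup $K^\x U_K$ of finite index. The eigenspace containing $\ff_0$ is therefore spanned by forms over $\ol\Q$, and by \eqref{E:wald} one of them has $P(f)\ne0$.

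Choose representatives $g_1,\dots,g_r$ for $G(F)^+\bs G(\wh F)/U_G$. The corresponding components are components of moduli schemes of finite type, so on them $\ff$ is integral outside a finite set of primes. Enlarge this set so that $g_{i,p}\in U_{G,p}$ outside it. Any $g\in G(\wh F^p)$ then lies in $\gamma g_iU_G$ with $\nu(\gamma)$ a $p$-adic unit, and \eqref{E:scale} shows that $\ff$ is integral on all of $\cM_p$. The assertion on $\omega_0$ is clear.
\end{proof}

\subsection{Reduction of the CM point}
Let $p\in\cP$ with $p\nmid N$. The embedding $\imath_p$ identifies the real places of $F$ with the places $v\mid p$. Let $\Sigma_p$ be the image of $\Sigma$, and let $\ol\cA_i$ be the reduction of $\cA_i$ to $\ol\F_p$.

\begin{lem}\label{L:D}
There are a totally definite quaternion algebra $D\supset K$ over $F$ acting on $\ol\cA_0$ by $K$-linear quasi-endomorphisms, an isomorphism $\wh D^p\simeq\wh B^p$ which is the identity on $\wh K^p$, and maximal orders $\cO_{D_v}\supset\cO_{K_v}$ for $v\mid p$, such that:
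\begin{enumerate}
\item $\gamma\in D^\x$ acts on the Tate module $\wh B^p$ by left multiplication, and $\gamma^*\lambda_0=\nrd(\gamma)\lambda_0$;
\item $D_v$ is a division algebra if and only if $v\in\Sigma_p$;
\item $\cO_{D_v}$ acts on $\ol\cA_0[v^\infty]$. If $v\in\Sigma_p$ corresponds to $\sigma$, it acts on $\omega_\sigma$ by a ring homomorphism $\xi_v:\cO_{D_v}\to\F_{p^2}$ extending the reduction of $\tau_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i=1,2$ the group $\ol\cA_i[v^\infty]$ has height two, dimension one and an action of $\Z_{p^2}$. So $\ol\cA_i$ is supersingular. By the Skolem--Noether theorem $\ol\cA_1$ and $\ol\cA_2$ are $K$-linearly isogenous, and $K$ is its own commutant in $\End(\ol\cA_1)\otimes\Q$. Thus
\[
D=\Hom_K(\ol\cA_1,\ol\cA_0)\otimes\Q=K\oplus\jj'K
\]
is a right $K$-space of dimension two, where $\jj':\ol\cA_1\to\ol\cA_2$ is an isogeny. It carries the totally positive hermitian form $(x,y)=x^\dagger y$, where $\dagger$ is the adjoint for the polarizations. The rules $\jj'x=\bar x\jj'$ and $\jj'^2=-(\jj',\jj')$ make $D$ a totally definite quaternion algebra. Since $\End_K(D)=\End_K(\ol\cA_0)\otimes\Q$, left multiplication gives an action of $D$ on $\ol\cA_0$.

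For supersingular varieties over $\ol\F_p$, the completions of the groups of homomorphisms are the groups of homomorphisms of Tate modules and of $p$-divisible groups. Hence $x\mapsto x(1)$ is an isometry $\wh D^p\simeq\wh B^p$ taking $1$ to $1$. On both sides the multiplication is determined by the hermitian form and the vector $1$, so this is an isomorphism of algebras. This proves (1).

The $\cO_{K_v}$-linear maps $\ol\cA_1[v^\infty]\to\ol\cA_2[v^\infty]$ form a free module of rank one. A generator $\jj_v$ is an isomorphism if the actions on the two Lie algebras agree. It has degree $p$ if they differ, that is, if $v\in\Sigma_p$. Accordingly $\jj_v^2$ is a unit or a uniformizer of $\Z_p$. This gives (2), and shows that $\cO_{D_v}=\cO_{K_v}\oplus\jj_v\cO_{K_v}$ is maximal. Left multiplication by $x\in\cO_{K_v}$ is $(x,\bar x)$ on the two factors, and left multiplication by $\jj_v$ has components $\jj_v$ and $-\jj_v^\dagger$. These maps are integral. Since $\omega_\sigma$ comes from $\ol\cA_1$, (3) follows.
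\end{proof}

\section{Toric periods modulo $p$}

\subsection{Choice of $p$}\label{SS:p}
From now on $p\in\cP$ satisfies the following conditions:
\begin{itemize}
\item[(P1)] $p\geq5$, $p\nmid N'$, and $p$ is unramified in $E$;
\item[(P2)] $P(f)$ is a unit at every place above $p$;
\item[(P3)] $A[\pp]$ is absolutely irreducible over $\cO_E/\pp$ for all $\pp\mid p$;
\item[(P4)] $A(K_w)[p]=A^\vee(K_w)[p]=0$ for all $w\mid N$.
\end{itemize}
These exclude only finitely many primes. For (P3) this follows from (H)(d) and the theorem of Faltings and Zarhin \cite{Zar} that, for large $p$, the $G_K$-module $A[p]$ is semisimple with commutant $\End_K(A)/p$.

Fix $\pp\mid p$ and an embedding $\imath_p$ inducing it. Let $\F\subset\ol\F_p$ be a sufficiently large finite field, and put
\[
M=A[\pp]\otimes_{\cO_E/\pp}\F.
\]

\subsection{Transfer to the definite algebra}
Let $O^+$ be the group of totally positive elements of $F$ that are units at $p$. The reduction $\ol m$ of $m$ is a character $O^+\to\F_{p^2}^\x$. By Chevalley's theorem it is trivial on the intersection of $O^+$ with some open compact subgroup of $(\wh F^p)^\x$. It therefore extends to a locally constant character
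\[
\mu:(\wh F^p)^\x\longrightarrow\F^\x.
\]
Put $U=U_B^p\cdot\prod_{v\mid p}\cO_{D_v}^\x\subset\wh D^\x$, and define characters of $U$ by
\[
\xi_p(u)=\prod_{v\in\Sigma_p}\xi_v(u_v),\qquad\xi(u)=\xi_p(u)\,\mu(\nrd u^p)^{-1}.
\]
Call a prime $w\nmid Np$ of $F$ \emph{good} if $\mu$ is unramified at $w$.

\begin{prop}\label{P:transfer}
There are a function $\phi:D^\x\bs\wh D^\x\to\F$ and a character $\psi:K^\x\bs\wh K^\x\to\F^\x$ with $\phi(gu)=\xi(u)\phi(g)$ for $u\in U$ and $\psi|_{U_K}=\xi^{-1}$, such that on ideles prime to $p$
\begin{equation}\label{E:phi}
\phi(g)=\mu(\nrd g)^{-1}\,\ol{f}(g),\qquad\psi(t)=\mu(t\bar t)\,\ol{\chi}(t),
\end{equation}
where $\ol f$ and $\ol\chi$ are the reductions of $f$ and $\chi$. In particular $\phi$ is an eigenform at the good primes, and
\[
P(\phi):=\sum_{t\in\cC}\psi(t)\phi(t)\neq0.
\]
\end{prop}

\begin{proof}
By Proposition~\ref{P:alg}, $f$ is integral on $(\wh B^p)^\x=(\wh D^p)^\x$. Let $\gamma\in D^\x$ be a unit in $\cO_{D_v}$ for all $v\mid p$. By Lemma~\ref{L:D}, $\gamma$ is an isomorphism from $(\ol\cA_0,\nrd(\gamma)\lambda_0,g)$ to $(\ol\cA_0,\lambda_0,\gamma g)$, and it acts on $\omega$ by $\xi_p(\gamma)$. Hence \eqref{E:scale} gives
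\[
\xi_p(\gamma)\,\ol f(\gamma g)=\ol m(\nrd\gamma)\,\ol f(g).
\]
So the function in \eqref{E:phi} satisfies $\phi(\gamma g)=\xi_p(\gamma)^{-1}\phi(g)$. By weak approximation $\wh D^\x=D^\x(\wh D^p)^\x U_p$, and thus $\phi$ extends uniquely to $\wh D^\x$ as required. Likewise $\psi(\gamma)=\xi_p(\gamma)$ for $\gamma\in K^\x$ a unit at $p$, embedded away from $p$, so $\psi$ extends too. Representing $\cC$ by ideles prime to $p$, we see that $P(\phi)$ is the reduction of $P(f)$. It is nonzero by (P2).
\end{proof}

Let $\mm$ be the ideal of the Hecke algebra $\F[T_w,S_w:w\text{ good}]$ that annihilates $\phi$.

\subsection{Galois representations}
Since $\phi$ is a function on the finite set $D^\x\bs\wh D^\x/\ker\xi$, its eigenvalues lift to an eigenform of parallel weight two in characteristic zero. By the Jacquet--Langlands correspondence and \cite{Tay}, there is a semisimple representation $\rho:G_F\to\mathrm{GL}_2(\F)$ such that $\rho(\Fr_w)$ has characteristic polynomial $X^2-T_wX+\mathrm Nw\,S_w$ modulo $\mm$ for good $w$. The central character of $\phi$ is $\psi^{-1}|_{\wh F^\x}$, so
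\begin{equation}\label{E:det}
\det\rho=\psi^{-1}|_{\wh F^\x}\cdot\ol\varepsilon_{\rm cyc}^{-1}.
\end{equation}
In particular $\rho$ is totally odd. The character $\mu$ cancels in $\rho\otimes\psi$. Comparing characteristic polynomials at split primes, by (H)(a) and (P3), we obtain
\begin{equation}\label{E:M}
M\simeq\Hom(\rho,\psi^{-1}),\qquad M^*(1)\simeq M^c
\end{equation}
as $G_K$-modules, where $M^c$ is the conjugate of $M$. Hence $\rho$ is absolutely irreducible.

\subsection{Local conditions at $p$}
Let $k$ be an unramified extension of $\Q_p$. A finite $\F[G_k]$-module is \emph{flat} if it is the generic fibre of a finite flat group scheme. A class in $H^1(k,W)$ is flat if the corresponding extension of $\F$ by $W$ is flat. We use the following facts, valid for $p\geq5$.
\begin{itemize}
\item[(F1)] Flatness is preserved by sums and subquotients, and depends only on the action of inertia. The tame characters of order dividing $e$ in a flat module are of the form $\theta^{a+bp}$ with $a,b\in\{0,1\}$ (\cite[\S3.3, \S3.4]{Ray}).
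\item[(F2)] The group $G_k^{t}$ acts trivially on a flat module for $t>1/(p-1)$, in particular for $t=1/2$ (\cite[Th\'eor\`eme A]{Fon}).
\item[(F3)] For $v\mid p$, the flat classes in $H^1(K_v,M)$ are spanned by the Kummer image of $A(K_v)$. Their annihilator under the Tate pairing is the space of flat classes in $H^1(K_v,M^c)$.
\end{itemize}
Call a class \emph{shallow} if its restriction to $G_k^{1/2}$ is zero.

\begin{lem}\label{L:shallow}
Let $v\in\Sigma_p$. Then $\rho$ is unramified at $v$, and a class in $H^1(K_v,M)$ or $H^1(K_v,M^c)$ is flat if and only if it is shallow.
\end{lem}

\begin{proof}
On inertia $\psi^{-1}$ is a fundamental character, say $\theta$; the other case is symmetric. Since $F_v=\Q_p$, the two tame characters of $\rho^*$ have order dividing $e$. By \eqref{E:M} and (F1) they lie in $\{\theta^{-1},1,\theta^{p-1},\theta^p\}$, and by \eqref{E:det} their product is trivial. So both are trivial, and the image of inertia is an abelian $p$-group. If it were nontrivial, it would have an upper break at least $1$ by the Hasse--Arf theorem, contrary to (F2).

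Thus $M$ and $M^c$ are locally extensions of two characters $\vartheta$, each fundamental on inertia, and their $H^1$ has dimension four. By (F2) flat classes are shallow, and by (F3) the dimensions of the two flat subspaces add up to four. So it suffices to show that the shallow classes in each $H^1(K_v,\vartheta)$ form at most a line.

Let $K'/K_v$ be cut out by $\vartheta$. It has ramification index $e$, and its Galois group $\Gamma$ has order prime to $p$. Let $U^i$ be the unit filtration of $K'$. Shallow classes are the $\Gamma$-equivariant maps $K'^\x\to\vartheta$ that vanish on $U^{e/2}$. For $i<e/2$, inertia allows a nonzero map on $U^i/U^{i+1}$ only when $i=1$ or $i=p$. The quotient $U^p/U^{p+1}$ consists of $p$-th powers. Finally, $(U^1/U^2)\otimes\F$ is induced from the representation $\theta\oplus\theta^p$ of the inertia subgroup of $\Gamma$, so it contains $\vartheta$ once.
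\end{proof}

\section{Heegner classes}

\subsection{Shimura curves}
Let $L/F$ be the Galois extension generated by $K(\mu_p)$ and the splitting fields of $\rho$, $\psi$ and $\psi^c$. A good prime $\ell$ of $F$ is \emph{admissible} if its Frobenius in $\Gal(L/F)$ is a complex conjugation. Then $\ell$ is inert in $K$, and
\begin{equation}\label{E:adm}
\mathrm N\ell\equiv-1\pmod p,\qquad T_\ell\phi=0.
\end{equation}
Fix an admissible $\ell$, and remove $T_\ell$ and $S_\ell$ from the Hecke algebra.

Let $\cB$ be the quaternion algebra obtained from $D$ by changing the invariants at $\ell$ and at one real place. Identify $\wh\cB^\ell$ with $\wh D^\ell$ and embed $K_\ell$ in $\cB_\ell$, so that $\wh K^\x\subset\wh\cB^\x$. Put $U'=U^\ell\cO_{\cB_\ell}^\x$, and view $\xi$ as a character of $U'$. Let $X/F$ be the projective Shimura curve of level $U'$. Let $\tilde X$ be the limit of the curves with maximal level at $\ell$, on which $\wh\cB^\x$ acts on the right. As $N\geq3$, the transition maps above $X$ are \'etale.

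The canonical model depends on a sign, which we choose so that (X2) holds. We recall four standard facts.
\begin{itemize}
\item[(X1)] If $\cB$ is split at $w$ and the level is maximal at $w$, then the Jacobian of the Shimura curve has good reduction at $w$. For $w\nmid p$, the relation $\Fr_w^2-T_w\Fr_w+\mathrm Nw\,S_w=0$ holds on its cohomology with coefficients in $\F$ (\cite{Car}).
\item[(X2)] Let $z\in\tilde X$ be a geometric point fixed by $K^\x$. Then $z$ is defined over $K^{\rm ab}$. On functions on $z\wh K^\x$, the element $\rec_K(t)$ acts either as right translation by $t$ for all $t$, or as right translation by $\bar t$ for all $t$.
\item[(X3)] Let $\cB$ be ramified at the finite place $w$, and let $D'$ be the totally definite algebra that is split at $w$ and agrees with $\cB$ at the other finite places. At a level $V^w\cO_{\cB_w}^\x\subset U'$, the curve has a regular semistable model over $\cO_w^{\rm ur}$ with formal completion
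\[
D'^\x\bs\bigl(\wh\Omega\x\Z\x(\wh\cB^w)^\x/V^w\bigr).
\]
Here $\wh\Omega$ is Drinfeld's formal upper half plane, and both $D'^\x$ and $\cB_w^\x$ act on $\Z$ through $\ord_w\circ\nrd$. The isomorphism is Hecke equivariant, and it extends equivariantly to deeper level at $w$, with $\Omega\x\Z$ replaced by Drinfeld's coverings.
\item[(X4)] Let $\Pi$ be a uniformizer of $\cB_w$. For one sign $\epsilon$, the operator $\Fr_w\Pi^{-\epsilon}$ acts trivially on the dual graphs of all the special fibres in (X3).
\end{itemize}
Statement (X2) is Shimura's reciprocity law. Indeed, in the complex uniformization, a point $[h,g]$ fixed by $K^\x$ has $h$ fixed by an embedding $K\to\cB$ that is conjugate under $g$ to the given one away from $\ell$. Statements (X3) and (X4) are the theorem of \v Cerednik and Drinfeld, in the form given in \cite{BZ} and \cite[Theorem~5.3]{Var}. Since $N\geq3$, the discrete groups involved act freely on the tree modulo the centre. They also preserve the parity of vertices, so the components of the special fibre are projective lines.

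\subsection{Definitions}
As $\phi\neq0$, the character $\xi$ is trivial on $U'\cap F^\x$. It therefore defines a rank one local system $\LL$ on $X$, whose sections are the functions $s$ on $\tilde X$ with $s(xu)=\xi(u)s(x)$. Fix $v_0\in\Sigma_p$ and an element
\begin{equation}\label{E:u0}
u_0\in\cO_{\cB_{v_0}}^\x\quad\text{with}\quad\nrd(u_0)=1,\quad\xi(u_0)\neq1.
\end{equation}
Since $u_0$ preserves each geometric component of $\tilde X$, we have $H^0(X_{\ol F},\LL)=0$. Putting $\VV=\LL\otimes\rho^*$, we get
\[
H^1(X,\VV)=\Hom_{G_F}\bigl(\rho,H^1(X_{\ol F},\LL)\bigr).
\]

Apply (X3) with $w=\ell$ and $D'=D$. Let $z_0\in\Omega$ be a fixed point of $K_\ell^\x$, and put $z=[z_0,0,1]\in\tilde X$. It is fixed by $K^\x$. By (X2), the map $t\mapsto zt$ comes from a morphism $Z\to X_K$, where $Z$ is a finite \'etale $K$-scheme with geometric points $\cC$. The functional
\[
P:H^0(Z_{\ol K},\LL)\longrightarrow\F,\qquad s\longmapsto\sum_{t\in\cC}\psi(t)s(zt)
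\]
is equivariant when $G_K$ acts on $\F$ by $\psi^{-1}$ or by its conjugate, according to the two cases of (X2). Let $M'$ be $M$ or $M^c$ correspondingly.

\begin{defn}
For $h\in H^1(X,\VV)$, the \emph{Heegner class} $\kappa(h)$ is the image of $h$ under
\[
H^1(X,\VV)\longrightarrow H^1(Z,\VV)=H^1\bigl(K,H^0(Z_{\ol K},\LL)\otimes\rho^*\bigr)\overset{P}{\longrightarrow}H^1(K,M').
\]
\end{defn}

Let $w\nmid N$ be a prime of $K$ and put $k=K_w^{\rm ur}$. All points of $Z$ are rational over $k$. So the restriction of $\kappa(h)$ to $G_k$ is a linear combination of the classes
\begin{equation}\label{E:points}
x^*h\in H^1(k,\VV_x)\simeq H^1(k,M')\qquad(x\in Z(k)).
\end{equation}
By (X2), each $x$ lifts to a $k$-point of any curve in the tower whose level below $w$ is that of $X$.

\subsection{Primes of good reduction}

\begin{lem}\label{L:good}
The class $\kappa(h)$ is unramified at the primes $w\nmid Np\ell$, and flat at the primes above $p$ outside $\Sigma_p$.
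\end{lem}

\begin{proof}
Write $w$ also for the prime of $F$ below $w$. If $w\nmid p$, Chevalley's theorem gives a character $\mu'$ of $F^\x\bs\wh F^\x$, unramified at $\ell$, that agrees with $\mu$ on $\cO_w^\x$; we may enlarge $\F$ to contain its values. If $w\mid p$, let $\mu'=1$. Then $\xi'=\xi\cdot(\mu'\circ\nrd)$ is trivial on $U_w$. Let $Y\to X$ be the curve of level $\ker\xi'$. Its Jacobian has good reduction at $w$.

The character $\mu'$ defines a function on the geometric components of $\tilde X$, on which $G_F$ acts by a character. So $\LL$ is a twist by a Galois character of the local system attached to $\xi'$. Thus the pullback of $\VV$ to $Y_k$ comes from the $G_k$-module $M'$, and the pullback $\alpha\in H^1(Y_k,M')$ of $h$ transforms under $U'$ by $\xi'$.

Let $y\in Y(k)$ lift a point $x$ in \eqref{E:points}. The points $y$ and $yu_0$ lie on the same component, with Jacobian $\mathcal J$, and
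\[
(\xi(u_0)-1)\,y^*\alpha=(yu_0)^*\alpha-y^*\alpha.
\]
Up to sign, the right side is the image of the Kummer class of $[yu_0]-[y]\in\mathcal J(k)$ under the map $\mathcal J[p]\to M'$ defined by $\alpha$. This Kummer class is zero if $w\nmid p$, and flat if $w\mid p$. The lemma follows from \eqref{E:u0} and (F1).
\end{proof}

\subsection{The primes in $\Sigma_p$}
Let $k=\Q_p^{\rm ur}$, with ring of integers $R$. Let $\cX$ be a connected regular proper semistable curve over $R$, whose special fibre has at least two components, all smooth. Let $\cH$ be a rank one $\F_{p^2}$-local system on $\cX_k$. It is tamely ramified along each component $C$, through a character $\theta_C$. As $p$ is a uniformizer along $C$, we may view $\theta_C$ as a character of $G_k$. By Abhyankar's lemma it is also the character of $\cH_x$, for any $x\in\cX(R)$ meeting $C$.

\begin{prop}\label{P:key}
Suppose that every $\theta_C$ is fundamental, and that $\theta_{C'}=\theta_C^p$ whenever two components $C\ne C'$ meet. Then $x^*\alpha$ is shallow for all $\alpha\in H^1(\cX_k,\cH)$ and all $x\in\cX(k)$.
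\end{prop}

The invariant used in the proof is a simple case of Kato's refined Swan conductor \cite{Kat}.

\begin{proof}
Since $\ol\varepsilon_{\rm cyc}=\theta^{p+1}$, the Cartier dual $\cH^D=\Hom(\cH,\mu_p)$ satisfies the same hypotheses as $\cH$. Let $Y\to\cX_k$ be its scheme of nonzero sections. This is a torsor under $\Delta=\F_{p^2}^\x$. The normalization $\cY$ of $\cX$ in $Y$ is totally ramified along each component $C$. Let $v_C$ be the valuation of the function field $k(Y)$ above $C$, normalized by $v_C(p)=e$.

\emph{Step 1: a negative line bundle.}
The section $x$ meets a unique component $C$, at a smooth point. Let $\beta:\Delta\to\mu_e(R)$ be the character by which $\Delta$ acts on the cotangent space of $v_C$. For a neighbour $C'$ the corresponding character is $\beta^p$. Let $\cN$ be the $\beta$-eigensheaf of the direct image of $\cO_\cY$. It is reflexive of rank one on a regular scheme, hence invertible. A local generator has $v_C=1$ and $v_{C'}=p$. Raising to the power $e$ therefore identifies $\cN^{\otimes e}$, near $C$, with $\cO(-C-p\sum C')$. If $C$ contains $n\geq1$ nodes, then $C\cdot C=-n$, and
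\begin{equation}\label{E:deg}
\deg(\cN|_C)=(n-pn)/e<0.
\end{equation}

\emph{Step 2: the leading term.}
For a $v_C$-unit $u\in k(Y)$, let $u_1$ and $u_\beta$ be its eigencomponents for the characters $1$ and $\beta$. Then $v_C(u-u_1-u_\beta)\geq2$. Hence
\[
\lead(u)=(u_\beta/u_1)|_C
\]
defines a homomorphism to the rational sections of $\cN|_C$. Extend it to $k(Y)^\x$ by $\lead(u)=e^{-1}\lead(u^ep^{-v_C(u)})$. It kills $p$-th powers and rational functions on $\cX$, and it commutes with \'etale localization on $\cX$.

The tautological map $\cH|_Y\to\mu_p$ turns $\alpha$ into a $\mu_p$-torsor on $Y$. Let $u\in k(Y)^\x$ be a Kummer generator for it. We claim that $\lead(u)$ is regular at every closed point $b\in C$. Let $O$ be the henselization of $\cX$ at $b$, and let $O'$ be the corresponding ring for $\cY$; it is local because the covering is totally ramified. Let $t_i\in O$ be equations for the one or two components through $b$. By Abhyankar's lemma $O'$ is contained in the regular ring $O''=O[t_i^{1/e}]$, which is finite over $O'$ of degree prime to $p$. Since $O''$ is factorial, the torsor is given over $O''[1/p]$ by a unit of $O''$ times a monomial in the $t_i^{1/e}$. Raise to the power $e$ and take the norm to $O'$. We find that, modulo $p$-th powers,
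\begin{equation}\label{E:u}
u=u'\prod t_i^{a_i}\qquad(u'\in O'^\x,\ a_i\in\Z).
\end{equation}
Here $u'_1\in O^\x$ and $u'_\beta\in\cN\otimes O$, which proves the claim. By \eqref{E:deg} we conclude that $\lead(u)=0$.

\emph{Step 3: specialization.}
Let $b$ be the reduction of $x$, and take $t_1=p$. Then $O'=O[p^{1/e}]$, and the fibre of $Y$ at $x$ is the spectrum of $k'=k(p^{1/e})$. Let $U^i$ be the unit filtration of $k'$. As $\lead(u')=0$, the class $u(x)$ of \eqref{E:u} in $k'^\x/k'^{\x p}$ lies in the image of $k^\x U^2$.

The restriction of $x^*\alpha$ to $G_{k'}$ amounts to a $\Gal(k'/k)$-equivariant map
\[
\cH^D_x\longrightarrow k'^\x/k'^{\x p},
\]
and the conjugates of $u(x)$ generate its image. So $u(x)$ lies in the isotypic part for $\{\theta,\theta^p\}$. Projecting onto that part, we see that $u(x)$ lies in the image of $U^2$.

The nonzero graded pieces of the image of $U^1$ in $k'^\x/k'^{\x p}$ are the $U^i/U^{i+1}$ with $p\nmid i$ and $i<pe/(p-1)=p^2+p$. The Galois group acts on the $i$-th piece by $\theta^i$. Among these indices, the only ones congruent to $1$ or $p$ modulo $e$ are $i=1$ and $i=p^2+p-1$. The first has been excluded, so $u(x)$ lies in the image of $U^{p^2+p-1}$. Its $p$-th root therefore generates an extension of $k'$ with ramification break at most $1$, and the same holds for its conjugates. Thus $x^*\alpha$ vanishes on $G_k^t$ for all $t>1/e$.
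\end{proof}

\begin{prop}\label{P:flat}
The class $\kappa(h)$ is flat at every $v\in\Sigma_p$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:shallow} it suffices to show that the classes \eqref{E:points} are shallow. Shrink the level away from $v$ until $\xi=\xi_v$ on it, and let $\cX$ be the connected component of the model (X3) that contains a lift of $x$. On $\cX_k$ we have $\LL=\cH\otimes_{\F_{p^2}}\F$, where $\cH$ is attached to $\xi_v$. As $\rho$ is unramified at $v$, the sheaf $\VV$ is a direct sum of copies of $\cH$.

By (X2), inertia acts on $\cH_x$ through $\xi_v|_{\cO_{K_v}^\x}$ or its conjugate, so by a fundamental character. The pullback of $\cH$ to $\Omega\x\Z$ comes from Drinfeld's first covering (whose geometry is described in \cite{Tei}). It is therefore $\mathrm{GL}_2(\Q_p)$-equivariant. Since $\xi_v(\Pi u\Pi^{-1})=\xi_v(u)^p$, its pullback by $\Pi$ is its conjugate under the Frobenius of $\F_{p^2}$. Two adjacent vertices of the tree are interchanged by an element $g$ with $\ord_p\det g=1$. Then $g\Pi^{-1}$ preserves each sheet of $\Omega\x\Z$ and interchanges the two components. Hence $\theta_{C'}=\theta_C^p$ for adjacent components, and by connectedness all the $\theta_C$ are fundamental. Proposition~\ref{P:key} now applies.
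\end{proof}

\section{Explicit reciprocity law}

\subsection{The residue sequence}
Let $k=F_\ell^{\rm ur}=K_\ell^{\rm ur}$, and let $\cX$ be the model of $X_k$ given by (X3). The sheaf $\LL$ extends to $\cX$, because $\xi$ is trivial at $\ell$. Put $\mathcal S=\bigoplus_CH^0(C,\LL)$, the sum being over the components of the special fibre. Purity and the Leray spectral sequence for $X_k\subset\cX$ give an exact sequence
\begin{equation}\label{E:res}
0\longrightarrow H^1(\cX,\LL)\longrightarrow H^1(X_k,\LL)\overset{\res}{\longrightarrow}\mathcal S(-1)\overset{I}{\longrightarrow}H^2(\cX,\LL)=\mathcal S(-1),
\end{equation}
where $I$ is the intersection matrix, up to sign. The sequence is equivariant for the Hecke operators, for $\Pi$ and for $\Fr_\ell$. Since $H^0(X_{\ol F},\LL)=0$, its second term is the space of inertia invariants in $H^1(X_{\ol F},\LL)$.

Put $\Phi=\Fr_\ell\Pi^{-\epsilon}$, as in (X4). The components are simply connected, so $H^1(\cX,\LL)$ is the cohomology of the dual graph, and $\Phi=1$ on it. On $\mathcal S(-1)$ we have $\Phi=\mathrm N\ell=-1$. Hence $\res$ kills the eigenspace $\Phi=1$ and induces an isomorphism
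\begin{equation}\label{E:split}
H^1(X_k,\LL)^{\Phi=-1}\simeq\ker I.
\end{equation}

Let $\mathcal T$ be the set of vertices of the tree of $\mathrm{GL}_2(F_\ell)$. Let $x_0\in\mathcal T$ be the vertex fixed by $U_\ell$; it is also the only vertex fixed by $K_\ell^\x$. The group $\mathrm{GL}_2(F_\ell)$ has two orbits on $\mathcal T\x\Z$, those of $(x_0,0)$ and $(x_0,1)$. So the set of components consists of two copies of $D^\x\bs\wh D^\x/U$, which are interchanged by $\Pi$. The point $zt$ reduces to the component indexed by $t$ in the first copy.

\subsection{Ramification of the Heegner classes}
The singular quotient of $H^1(K_\ell,M')$ embeds in $H^1(k,M')=\Hom(\rho,\F(-1))$. Write $\partial_\ell$ for the resulting map, and fix a basis of $\F(-1)$. The pullback of a class to a section through $C$ has the same residue as the class has along $C$. Therefore
\begin{equation}\label{E:formula}
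\partial_\ell\kappa(h)(a)=\sum_{t\in\cC}\psi(t)\,\res(h(a))(t)\qquad(a\in\rho),
\end{equation}
where $t$ is taken in the first copy.

\begin{thm}\label{T:ERL}
There are a basis $a_+,a_-$ of $\rho$ and elements $h_+,h_-\in H^1(X,\VV)$ such that
\[
\partial_\ell\kappa(h_\pm)(a_\pm)=P(\phi),\qquad\partial_\ell\kappa(h_\pm)(a_\mp)=0.
\]
In particular, the classes $\kappa(h_\pm)$ span the singular quotient of $H^1(K_\ell,M')$.
\end{thm}

\begin{proof}
Let $\phi_0\in\mathcal S$ equal $\phi$ on the first copy and $0$ on the second. Then $I\phi_0=(-(\mathrm N\ell+1)\phi,T_\ell\phi)$, which is zero by \eqref{E:adm}. The operator $\Pi^2$ acts on $\phi_0$ by the eigenvalue of $S_\ell$; write this eigenvalue as $b^2$. The elements
\[
\phi_\pm=\phi_0\pm b^{-1}\Pi\phi_0
\]
lie in $\ker I$, are killed by $\mm$, satisfy $\Pi\phi_\pm=\pm b\phi_\pm$, and equal $\phi$ on the first copy. By \eqref{E:split} they lift to classes $\alpha_\pm$ with $\Phi\alpha_\pm=-\alpha_\pm$, lying in the $G_F$-modules
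\[
H_\pm=H^1(X_{\ol F},\LL)[\mm]^{\Pi=\pm b}.
\]

The order of $\xi$ is prime to $p$, so $H^1(X_{\ol F},\LL)$ is a summand of the cohomology of the curve of level $\ker\xi$. By (X1) and the Chebotarev theorem, every $g\in G_F$ satisfies on $H_\pm$ the characteristic polynomial of $\rho(g)$. As $\rho$ is absolutely irreducible of dimension two, the theorem of Boston, Lenstra and Ribet \cite{BLR} shows that $H_\pm$ is a direct sum of copies of $\rho$.

Now $\Fr_\ell\alpha_\pm=\mp b^\epsilon\alpha_\pm$. So the numbers $\mp b^\epsilon$ are the two distinct eigenvalues of $\rho(\Fr_\ell)$. Let $a_\pm$ be corresponding eigenvectors. Then $\alpha_\pm=h_\pm(a_\pm)$ for some $h_\pm\in\Hom_{G_F}(\rho,H_\pm)$. The vector $h_\pm(a_\mp)$ is fixed by inertia and by $\Phi$, so its residue is zero. The two formulas now follow from \eqref{E:formula}, and the last assertion from Proposition~\ref{P:transfer}.
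\end{proof}

\section{The arithmetic applications}

\subsection{Vanishing of Selmer groups}\label{SS:descent}
Let $\Sel(K,M)\subset H^1(K,M)$ be the extension of scalars to $\F$ of the $\pp$-Selmer group of $A$. Its elements are unramified outside $Np$ and flat above $p$.

\begin{lem}\label{L:cheb}
For each nonzero $s\in H^1(K,M)$ there is an admissible prime $\ell$ with $\loc_\ell(s)\neq0$.
\end{lem}

\begin{proof}
Let $\gamma\in G_K$ be an element of inertia at $v_0$ such that $\theta(\gamma)$ has order $e$. By Lemma~\ref{L:shallow} we have $\rho(\gamma)=1$. So $\gamma$ is central in $\Gal(L/K)$, and it acts on $M$ by the scalar $\psi(\gamma)^{-1}\ne1$. Hence $H^1(\Gal(L/K),M)=0$, and $s$ restricts to a nonzero equivariant homomorphism $s:G_L\to M$.

Suppose that $s(cgc)+s(g)=0$ for all $g\in G_L$. Replacing $g$ by $\gamma g\gamma^{-1}$ gives
\[
\psi^c(\gamma)^{-1}s(cgc)+\psi(\gamma)^{-1}s(g)=0.
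\]
Since $\psi^c(\gamma)=\psi(\gamma)^p\neq\psi(\gamma)$, this forces $s|_{G_L}=0$, which is false. So $s((cg)^2)\neq0$ for some $g\in G_L$. By the Chebotarev theorem there is a good prime $\ell$ whose Frobenius, in a finite Galois extension of $F$ containing $L$ and splitting $s$, is $cg$. This prime has the required properties.
\end{proof}

\begin{thm}\label{T:Sel}
If $p\in\cP$ satisfies {\rm(P1)--(P4)}, then $\Sel(K,M)=0$ for every $\pp\mid p$.
\end{thm}

\begin{proof}
Let $s\in\Sel(K,M)$ and let $\ell$ be admissible. Consider the classes $\kappa(h_\pm)$ of Theorem~\ref{T:ERL}. If $M'=M$, replace them by their conjugates under $c$. By \eqref{E:M} we obtain classes $\kappa_\pm\in H^1(K,M^*(1))$ that span the singular quotient at $\ell$. By Lemma~\ref{L:good} and Proposition~\ref{P:flat} they are unramified outside $Np\ell$ and flat above $p$.

The local Tate pairings of $s$ with $\kappa_\pm$ sum to zero. They vanish at $w\nmid Np\ell$, where both classes are unramified, and above $p$ by (F3). They vanish at $w\mid N$ because $H^1(K_w,M)=0$, by (P4), local duality and the local Euler characteristic formula. So they vanish at $\ell$ as well. The unramified subspace of $H^1(K_\ell,M)$ is dual to the singular quotient of $H^1(K_\ell,M^*(1))$, and hence $\loc_\ell(s)=0$. As $\ell$ was arbitrary, $s=0$ by Lemma~\ref{L:cheb}.
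\end{proof}

\begin{proof}[Proof of Theorem A]
By \S\ref{SS:p} and Theorem~\ref{T:Sel}, the $p$-Selmer group of $A$ vanishes for all but finitely many $p\in\cP$. For these primes $A(K)/pA(K)=0$ and $\Sha(A/K)[p]=0$. The Mordell--Weil theorem shows that $A(K)$ is finite. The isogeny made at the outset affects only finitely many $p$.
\end{proof}

\subsection{Ring class fields and hypergeometric curves}

\begin{proof}[Proof of Theorem B]
Let $E'\subset\ol\Q$ be generated over $E$ by the values of $\varphi$. Let $A_\varphi$ be the twist of $A\otimes_{\cO_E}\cO_{E'}$ by $\varphi^{-1}:\Gal(H/K)\to\cO_{E'}^\x$. It has dimension $[E':\Q]$, and $L(A_\varphi,s)=L(A,\varphi,s)$. By Faltings' theorem, condition (d) is equivalent to the absolute irreducibility of the associated two-dimensional Galois representations, so it is preserved by twisting. Thus $A_\varphi$ satisfies (H) with the pair $(\pi,\chi\varphi)$. By Theorem~A,
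\[
(A(H)\otimes\Q\otimes_E\C)^\varphi=A_\varphi(K)\otimes\Q\otimes_{E'}\C=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary C]
The nontrivial element of $\Gal(K/F)$ acts on $E\subset\End_K(J)\otimes\Q$ by complex conjugation. So the Hasse--Weil $L$-function of $J/F$ is the product of the functions $L(J_K,s)$ over the embeddings of $E$, taken up to complex conjugation. Each factor is holomorphic at $s=1$ by (H), so none of them vanishes there. By Theorem~A the group $J(K)$ is finite, and it contains $J(F)$.
\end{proof}

\begin{thebibliography}{BDR15}

\bibitem[BD97]{BD97} M.~Bertolini and H.~Darmon, \emph{A rigid analytic Gross--Zagier formula and arithmetic applications}, Ann. of Math. \textbf{146} (1997).

\bibitem[BD05]{BD05} M.~Bertolini and H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. \textbf{162} (2005).

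\bibitem[BDR15]{BDR} M.~Bertolini, H.~Darmon and V.~Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch--Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-series}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[BLR91]{BLR} N.~Boston, H.~W. Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris \textbf{312} (1991).

\bibitem[BZ95]{BZ} J.-F. Boutot and T.~Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, Universit\"at Bielefeld, 1995.

\bibitem[BS26]{BSV} A.~Burungale and M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II: A rank-zero $p$-adic Gross--Zagier formula and applications}, arXiv:2612.04472.

\bibitem[Car86]{Car} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

\bibitem[CH18]{CH} F.~Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

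\bibitem[Che51]{Che} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951).

\bibitem[DLP19]{DLP} L.~Demb\'el\'e, D.~Loeffler and A.~Pacetti, \emph{Non-paritious Hilbert modular forms}, Math. Z. \textbf{292} (2019).

\bibitem[Fon85]{Fon} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985).

\bibitem[Ghi04]{Ghi} A.~Ghitza, \emph{Hecke eigenvalues of Siegel modular forms (mod $p$) and of algebraic modular forms}, J. Number Theory \textbf{106} (2004).

\bibitem[Kat89]{Kat} K.~Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. \textbf{83} (1989).

\bibitem[KLZ17]{KLZ} G.~Kings, D.~Loeffler and S.~L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. \textbf{5} (2017).

\bibitem[Kol90]{Kol} V.~A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

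\bibitem[KL91]{KL} V.~A. Kolyvagin and D.~Yu. Logach\"ev, \emph{Finiteness of Sha over totally real fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{55} (1991).

\bibitem[Kot92]{Kot} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Lon06]{Lon} M.~Longo, \emph{On the Birch and Swinnerton-Dyer conjecture for modular elliptic curves over totally real fields}, Ann. Inst. Fourier \textbf{56} (2006).

\bibitem[Nek12]{Nek} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012).

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque \textbf{382} (2016).

\bibitem[Ray74]{Ray} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974).

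\bibitem[Red13]{Red} D.~Reduzzi, \emph{Hecke eigensystems for automorphic forms (mod $p$) of PEL type and algebraic modular forms}, Math. Ann. (2013).

\bibitem[Ser96]{Ser} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. \textbf{95} (1996).

\bibitem[Tay89]{Tay} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989).

\bibitem[Tei90]{Tei} J.~Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier \textbf{40} (1990).

\bibitem[Var98]{Var} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. \textbf{49} (1998).

\bibitem[Wal85]{Wal} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

\bibitem[Zar85]{Zar} Yu.~G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. \textbf{79} (1985).

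\bibitem[Zha01]{Zha} S.-W. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. \textbf{153} (2001).

\end{thebibliography}
\end{document}
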